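\documentclass[12pt]{amsart}
\usepackage{amssymb}
\allowdisplaybreaks
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\St}{\mathfrak{St}}
\newcommand{\PSt}{\mathfrak{PSt}}
\newcommand{\G}{\mathfrak{G}}
\newcommand{\U}{\mathfrak{U}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\e}{\varepsilon}
\newcommand{\pair}[2]{\langle #1,#2^\vee\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}

\begin{document}

\title[Curtis-Tits presentations of Kac-Moody groups]{Which Kac-Moody groups over rings have Curtis-Tits presentations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Allcock showed that the Steinberg group of an irreducible affine root system of rank${}\geq3$, over any commutative ring, is defined by relations involving at most two nodes of the Dynkin diagram. We determine all generalized Cartan matrices $A$ and commutative rings $R$ for which his presentation is valid. The answer is an explicit condition on the diagram near its multiple bonds. It depends on a nonzero $R$ only through whether $\F_2$ and $\F_3$ are quotients of~$R$. When it fails, neither the Steinberg group nor the Kac-Moody group is finitely presented. This classifies the finitely presented Kac-Moody groups over $\Z$ and over every finite field. In particular it proves the conjecture that those of non-$2$-spherical type are never finitely presented.
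\end{abstract}

\maketitle

\section{Introduction}
\label{sec-intro}

\noindent
Let $A$ be a generalized Cartan matrix, which we identify with its Dynkin diagram, and let $R$ be a nonzero commutative ring. The Steinberg group $\St_A(R)$ and its quotient, the Kac-Moody group $\G_A(R)$, are defined by a Chevalley relation for every prenilpotent pair of real roots \cite{Tits,MR}. Keeping only the pairs that lie in finite root systems gives Allcock's pre-Steinberg group $\PSt_A(R)$. It has an explicit presentation on generators $S_i$ and $X_i(t)$, with $i$ a node and $t\in R$, in which every relation involves at most two nodes \cite[Thm.~1.2]{Amalgams}. So one would like to know when the natural surjection $\PSt_A(R)\to\St_A(R)$ is an isomorphism.

The main theorem of \cite{Affine} says that it is one, for every $R$, if $A$ is irreducible affine of rank${}\geq3$. Allcock and Carbone \cite{AC} treated the simply-laced hyperbolic diagrams. The most general result we know of is \cite[Thm.~1.1]{Amalgams}, which adds two cases. The first is that $A$ is $3$-spherical. The second is that $A$ is $2$-spherical, that $R$ has no quotient $\F_2$ if $A$ has a multiple bond, and that $R$ has no quotient $\F_3$ if $A$ has a triple bond. Over fields the second case goes back to Abramenko and M\"uhlherr \cite{AM}. (A diagram is $k$-spherical if its subdiagrams with at most $k$ nodes have finite Weyl groups.) In the other direction, Bischof \cite{Bischof} proved that the Kac-Moody groups over $\F_2$ whose diagram is a triangle of double bonds are not finitely presented. Abramenko and Gates \cite{AG} did the same over all finite fields for some families of non-$2$-spherical diagrams.

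We give a necessary and sufficient condition. A \emph{neighbor} of a subdiagram $J$ is a node outside $J$ that is joined to~$J$. A neighbor $q_1$ \emph{begins a tail} if its component in $A-J$ is a chain $q_1,\dots,q_l$ of single bonds ($l\geq1$) and none of $q_2,\dots,q_l$ is joined to~$J$. Table~\ref{tab-cores} lists four types of subdiagram, called \emph{cores}. Each type comes with a prime~$p$, and with a description of the neighbors to be called \emph{free} and \emph{special}. A core is \emph{tame} if all its neighbors are free, with at most one exception, which must be special and begin a tail. We call $A$ \emph{$R$-admissible} if it is $2$-spherical and every core for which $\F_p$ is a quotient of $R$ is tame.

\begin{table}[ht]
\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{ccp{3.1cm}p{3.7cm}p{2.9cm}}
type&$p$&core&free neighbors&special neighbors\\
\hline
I&$2$&$s,t$ joined by a double bond&joined to just one of $s,t$, by a single or double bond&joined to both by single bonds\\
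II&$3$&$s,t$ joined by a triple bond&as for type I&as for type I\\
III&$2$&a chain $r,s,t$ of two double bonds&joined only to $r$ or only to $t$, by a single bond&joined only to $s$, by a single bond\\
IV&$2$&$a$ (short) and $b$ (long) joined by a triple bond&joined only to $a$, by a single bond&joined only to $b$, by a single bond\\
\end{tabular}
\medskip
\caption{The cores. Arrows matter only in type~IV.}
\label{tab-cores}
\end{table}

\begin{theorem}[Presentation of Steinberg and Kac-Moody groups]
\label{thm-main}
For any generalized Cartan matrix $A$ and any nonzero commutative ring $R$, the following are equivalent:
\begin{enumerate}
\item $A$ is $R$-admissible;
\item $\PSt_A(R)\to\St_A(R)$ is an isomorphism;
\item $\St_A(R)$ has a presentation on the generators $S_i$, $X_i(t)$ with relators of bounded length;
\item $\G_A(R)$ has such a presentation.
\end{enumerate}
If they fail, then neither $\St_A(R)$ nor $\G_A(R)$ is finitely presented.
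\end{theorem}

A triple bond that is tame of type~IV is also tame of type~II. So the presentation holds over all rings just if it holds over~$\F_2$. This is so for the affine diagrams of rank${}\geq3$ and the $3$-spherical ones, and for many others. Examples are the chains with Coxeter labels $4,4,3$ or $6,3,\dots,3$, with any arrows. On the other hand, it fails over $\F_2$ for the chain with labels $4,4,4$, although all its proper connected subdiagrams are spherical or affine. Among the hyperbolic triangle groups, only $(3,3,4)$ is admissible over $\F_2$ or~$\Z$. Over $\F_3$ the admissible ones are $(3,3,4)$, $(3,4,4)$, $(4,4,4)$, $(2,4,6)$ and $(3,3,6)$.

When the presentation fails, it cannot be repaired by using larger subdiagrams:

\begin{corollary}[Curtis-Tits presentation]
\label{cor-CT}
Suppose $A$ is connected of rank${}\geq3$. If $A$ is $R$-admissible, then $\St_A(R)$ is the direct limit of the groups $\St_B(R)$ for the subdiagrams $B$ of rank${}\leq2$. Otherwise it is not even the direct limit of the groups $\St_B(R)$ for all proper subdiagrams~$B$. The same holds with $\G$ in place of~$\St$.
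\end{corollary}

\begin{corollary}[Finite presentability]
\label{cor-fp}
Suppose $R$ is finitely generated as an abelian group, for example $\Z$ or a finite field. Then each of $\St_A(R)$ and $\G_A(R)$ is finitely presented if and only if $A$ is $R$-admissible. In particular, for $q\geq4$ the group $\G_A(\F_q)$ is finitely presented if and only if $A$ is $2$-spherical.
\end{corollary}

That $\G_A(\F_q)$ is never finitely presented for non-$2$-spherical $A$ is the conjecture stated in \cite{AG}; see also \cite{Bischof}.

The isomorphism is proved in section~\ref{sec-iso} by induction on the distance between two walls, as in \cite[\S11]{Amalgams}. The new point is to follow a minimal counterexample backward through the diagram when the rank~$2$ argument does not eliminate it. For the converse, section~\ref{sec-obstruction} builds classes in $H^2$ as cup products of characters of unipotent groups, and uses them in the spirit of Brown's criterion \cite{Brown}. Section~\ref{sec-traps} constructs the characters. In the $2$-spherical case they come from the failure of the simple root groups to generate the unipotent groups of $B_2(\F_2)$, $G_2(\F_2)$ and $G_2(\F_3)$. This failure is the source of the restrictions in \cite{AM}, and Bischof's work exploits it for $B_2(\F_2)$.

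\section{Steinberg and pre-Steinberg groups}
\label{sec-background}

\noindent
We use the definitions of \cite[\S3]{Affine}, and recall what we need. Write $I$ for the set of nodes, $W$ for the Weyl group and $\Phi$ for the set of real roots. A node also denotes its simple reflection. For $J\subseteq I$ we write $W_J$ and $\Phi_J$ for the standard parabolic subgroup and subsystem, and $J^\perp$ for the set of nodes outside $J$ and not joined to it.

Each root $\alpha$ has a root group $\U_\alpha=\{x_\alpha(t):t\in R\}$, parameterized up to sign. The group $\St_A(R)$ is generated by these, subject to the Chevalley relations for all prenilpotent pairs and to the Morita-Rehmann relations. The latter make the $S_i$ permute the root groups as $W$ permutes the roots. The group $\PSt_A(R)$ is defined in the same way, except that Chevalley relations are imposed only for \emph{classical} pairs, those lying in a finite root system of rank${}\leq2$. The Chevalley involution, which exchanges $\U_\alpha$ and $\U_{-\alpha}$, acts on both groups. The relators in Allcock's presentation of $\PSt_A(R)$, written out in \cite[\S2]{Affine}, have bounded length. One obtains $\G_A(R)$ from $\St_A(R)$ by adding relators of bounded length, each involving one node.

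For chambers $x,y$ let $\Psi(x,y)$ be the set of roots containing $x$ but not~$y$, and put $\Psi(w)=\Psi(1,w)$ for $w\in W$. Such a set $\Psi$ determines a nilpotent group $\U_\Psi$. It is the product of its root groups, and is presented by their Chevalley relations \cite[\S\S3.4--3.6]{Tits}.

A prenilpotent pair that is not classical is \emph{nested}: one half-space contains the other. Its relation is well known \cite{Tits,Morita}.

\begin{lemma}
\label{lem-nested}
Suppose $\gamma\subsetneq\delta$. Then $\U_\gamma$ and $\U_\delta$ commute in $\St_A(R)$ unless $\beta=\gamma+\delta$ is a root. In that case $\gamma\subsetneq\beta$, $\pair\gamma\beta=1$, and
$[x_\gamma(t),x_\delta(u)]=x_\beta(\pm\pair\beta\gamma tu)$.
\end{lemma}

\begin{proof}
If $\beta=i\gamma+j\delta$ is a root with $i,j\geq1$, then it is real and pairs positively with $\gamma$ and~$\delta$. So $2=i\pair\gamma\beta+j\pair\delta\beta$ forces all four numbers to be~$1$. The $\gamma$-string through $\delta$ therefore ends at~$\beta$, and the structure constant is $\pm(\pair\delta\gamma+2)$.
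\end{proof}

By a \emph{plane} we mean a conjugate of an irreducible finite $\Phi_J$ with $|J|=2$. A chamber determines a positive system in each plane.

\begin{lemma}
\label{lem-rank2}
Let $\U$ be the unipotent group of a positive system in a plane, with simple roots $\sigma$ (short) and $\lambda$ (long).
\begin{enumerate}
\item
$\U$ is generated by $\U_\sigma$ and $\U_\lambda$ in type $A_2$, in type $B_2$ if $R$ has no quotient $\F_2$, and in type $G_2$ if $R$ has no quotient $\F_2$ or~$\F_3$. In type $B_2$ it is always generated by these and either other root group. In type $G_2$ it is always generated by these and $\U_{\sigma+\lambda}$, and also by these and $\U_{3\sigma+\lambda}$ if $R$ has no quotient~$\F_2$.
\item
Suppose $R=\F_p$ with $p=2$ or~$3$. A homomorphism $\U\to\F_p$ may be arbitrary on the simple root groups. It vanishes on all the others, except that it may be nonzero on both members of a \emph{linked pair}, where its value on either one determines its value on the other. The linked pairs are $\{\sigma+\lambda,2\sigma+\lambda\}$ in types $B_2$ and $G_2$ when $p=2$, and $\{\sigma+\lambda,3\sigma+\lambda\}$ in type $G_2$ when $p=3$.
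\end{enumerate}
\end{lemma}

\begin{proof}
Write the abelianization of $\U$ additively. In type $A_2$ the Chevalley relations become $x_{\sigma+\lambda}(t)=0$. In type $B_2$ they become
\[
x_{\sigma+\lambda}(tu)=\pm x_{2\sigma+\lambda}(t^2u),\qquad x_{2\sigma+\lambda}(2t)=0.
\]
In type $G_2$ they become $x_{3\sigma+2\lambda}(t)=x_{3\sigma+\lambda}(3t)=x_{2\sigma+\lambda}(2t)=0$ and
\[
x_{\sigma+\lambda}(tu)=\pm x_{2\sigma+\lambda}(t^2u)\pm x_{3\sigma+\lambda}(t^3u).
\]
This gives (2). Comparing with $t=1$ and separating $2$- and $3$-torsion gives $x_{2\sigma+\lambda}((t^2-t)u)=0$, and in type $G_2$ also $x_{3\sigma+\lambda}((t^3-t)u)=0$. The elements $t^2-t$ generate the unit ideal unless $R$ has a quotient $\F_2$, and the $t^3-t$ do so unless $R$ has a quotient $\F_2$ or~$\F_3$. Now (1) follows, since a subgroup of a nilpotent group that surjects to the abelianization is the whole group.
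\end{proof}

\section{Roots and walls}
\label{sec-walls}

\noindent
We regard roots as half-spaces of the Davis complex $\Sigma$ of~$W$. We also regard them as vectors in the geometric representation~$V$, with $(\alpha_i,\alpha_i)=2$ and $(\alpha_i,\alpha_j)=-k_{ij}$. Here $k_{ij}=0$, $1$, $\sqrt2$, $\sqrt3$ or $2$ according as $ij$ has order $2$, $3$, $4$, $6$ or~$\infty$. Linear combinations are taken in $V$, except in computations with coroots, which take place in the root lattice.

The following facts are standard; see \cite{AB,BB}. The signs of $(\alpha,\beta)$ and $\pair\alpha\beta$ agree. A positive root has connected support, and its nonzero coefficients are at least~$1$. Two distinct walls cross just if $|(\alpha,\beta)|<2$. Then the pair is classical, $|\pair\alpha\beta|\leq3$, and $(\alpha,\beta)\in\{0,\pm1,\pm\sqrt2,\pm\sqrt3\}$. If $(\alpha,\beta)\leq-2$ and $\alpha,\beta$ share a chamber, then $-\alpha\subsetneq\beta$. Walls and half-spaces are convex. A reflection subgroup is a Coxeter group, whose simple roots are determined by the choice of a chamber \cite{Dyer}.

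Suppose $h_0\supset h_1$ are roots with $(h_0,h_1)>2$. Setting $h_{j+1}=-s_{h_j}h_{j-1}$ gives $h_0\supset h_1\supset h_2\supset\cdots$, which we call a \emph{hyperbolic chain}. The next lemma is an easy instance of results of Caprace \cite{Caprace}.

\begin{lemma}
\label{lem-chain}
In a hyperbolic chain, a wall that crosses $\partial h_0$ and $\partial h_{50}$ is orthogonal to every~$h_j$.
\end{lemma}

\begin{proof}
If $\gamma$ is its root then the numbers $b_j=(\gamma,h_j)$ satisfy $b_{j+1}=(h_0,h_1)b_j-b_{j-1}$. The wall crosses $\partial h_0,\dots,\partial h_{50}$, so $b_0,\dots,b_{50}$ take at most seven values and some consecutive pair repeats. So the sequence is periodic. Since $(h_0,h_1)>2$, it is zero.
\end{proof}

Two disjoint walls, or their roots, are \emph{strongly separated} if no wall crosses both. We borrow this notion from the theory of cube complexes \cite{CS}, and prove the existence statement we need directly. Call $A$ \emph{large} if it is connected and has roots $\alpha,\beta$ with $|(\alpha,\beta)|>2$.

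\begin{lemma}
\label{lem-strong}
If $A$ is large, then the roots contained in any given root $h$ span~$V$, and one of them is strongly separated from~$h$.
\end{lemma}

\begin{proof}
Let $L_h$ be the set of roots $\rho$ with $|(\rho,h)|>2$. Suppose $\rho\in L_h$ and that a root $\sigma$ is not orthogonal to both $h$ and~$\rho$. Then the dihedral group $\langle s_h,s_\rho\rangle$ has roots $\rho_n$ such that $|(\rho_n,\sigma)|$ and $|(\rho_n,h)|$ tend to infinity. So $L_\sigma\neq\emptyset$. Also $\rho_n$ and $s_{\rho_n}\sigma$ lie in $L_h$ for large~$n$, so $\sigma$ lies in the span of~$L_h$. Since $A$ is connected, the first conclusion shows that every $L_h$ is nonempty. By the second, each root either lies in the span of $L_h$ or is orthogonal to it. So $L_h$ spans~$V$. For $\rho\in L_h$, one of $\pm\rho,\pm s_h\rho$ is contained in~$h$, and the first claim follows.

Now choose $h_0\subsetneq h$ to minimize the dimension of the space $V_0$ spanned by the roots whose walls cross both $\partial h$ and~$\partial h_0$. Suppose $\gamma$ is such a root. Choose $\rho\in L_{h_0}$ with $(\rho,\gamma)\neq0$. The group $\langle s_{h_0},s_\rho\rangle$ has a hyperbolic chain starting with~$h_0$. By lemma~\ref{lem-chain}, the roots whose walls cross $\partial h$ and $\partial h_{50}$ lie in $V_0\cap\rho^\perp$. This contradicts minimality.
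\end{proof}

\section{The isomorphism $\PSt_A(R)\to\St_A(R)$}
\label{sec-iso}

\noindent
In this section we assume that $A$ is $R$-admissible and prove that $\PSt_A(R)\to\St_A(R)$ is an isomorphism. Say that a prenilpotent pair \emph{fails} if its Chevalley relations do not hold in $\PSt_A(R)$. Failure is invariant under $W$ and under negation, and classical pairs do not fail.

Suppose some pair fails. Let $n$ be the least length of an element $w$ for which $\Psi(w)$ contains a failing pair, and let $\B$ be the set of these elements of length~$n$. Then $n\geq3$ and $\B$ is closed under inversion. For any reduced word for $w\in\B$, the failing pair consists of the first and last roots crossed by the corresponding gallery. We will show that $\B$ is empty. A \emph{descent} of $g\in W$ is a node $i$ with $\ell(gi)<\ell(g)$.

\begin{lemma}
\label{lem-moves}
Suppose $w=gst\in\B$, where $s,t\in I$ and $\ell(g)=n-2$.
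\begin{enumerate}
\item $w$ has only one descent, and neither $s$ nor $t$ is a descent of~$g$.
\item $s$ and $t$ are joined by a double or triple bond.
\item If the bond is double, then $R$ has a quotient $\F_2$, and $gts\in\B$.
\item If it is triple, with short node $a$ and long node $b$, then $gba\in\B$. If moreover $R$ has no quotient $\F_2$, then it has a quotient $\F_3$, and $gab\in\B$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $w$ had two descents, then the failing pair would consist of two walls of the chamber~$w$, and would be classical. So there is one descent, and $s,t$ are joined. Write $w=g_0u$, with $u\in W_{\{s,t\}}$ and $g_0$ having no descent in $\{s,t\}$. The failing pair $\alpha,\beta$ is not classical, so $g_0\neq1$, and its first root $\alpha$ lies in $\Psi(g_0)$. Each root of $P=g_0\Phi_{\{s,t\}}^+$ can be crossed within $2$ steps of~$g_0$, or within $3$ steps if the bond is triple. By the minimality of $n$, either $\ell(u)=2$, or else $\ell(u)=3$ and the bond is triple.

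Let $\Psi=\Psi(g_0)\cup P$. Both $\Psi$ and $\Psi'=\Psi-\{\alpha\}$ have the form $\Psi(x,y)$, and $\U_\alpha$ normalizes $\U_{\Psi'}$ in $\U_\Psi$. Suppose no pair in $\Psi'$ fails, so that $\U_{\Psi'}$ maps to $\PSt_A(R)$. The elements of $\U_{\Psi'}$ on which this map intertwines the conjugation actions of $\U_\alpha$ form a subgroup. Therefore:
\begin{itemize}
\item[$(*)$] if $\U_P$ is generated by root groups $\U_\gamma$ such that $\alpha,\gamma$ does not fail, then $\alpha,\beta$ does not fail.
\end{itemize}
Any pair in $\Psi'$ that is not inside $P$ is crossed by a gallery of length at most $\ell(g_0)+2$. A gallery of this length is needed only when the bond is triple and the last three steps lie in the residue $g_0W_{\{s,t\}}$.

Suppose $\ell(u)=3$. Then $\ell(g_0)+2<n$, so $(*)$ applies. The roots of $P$ within $2$ steps of $g_0$ do not fail with~$\alpha$, and their root groups generate $\U_P$ by lemma~\ref{lem-rank2}. This is a contradiction. So no element of $\B$ has a reduced word ending in three alternating letters. This proves (1), and $g_0=g$.

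Now $\ell(g_0)+2=n$. By what we just proved, again no pair in $\Psi'$ fails. The simple roots of $P$ do not fail with $\alpha$. So (2)--(4) follow from $(*)$ and lemma~\ref{lem-rank2}, because the last roots of $gba$ and $gab$ are the roots called $\sigma+\lambda$ and $3\sigma+\lambda$ there.
\end{proof}

We will use (1) and (2) constantly: a reduced word for an element of $\B$ cannot begin or end with two nodes that are unjoined or joined by a single bond.

\begin{lemma}
\label{lem-tail}
Suppose $J$ is a tame core, $v\in W_J$, $g\neq1$, and $gv\in\B$ with $\ell(gv)=\ell(g)+\ell(v)$. Suppose $v\neq1$, that no descent of $g$ lies in $J$, and that none is a free neighbor of~$J$. Then $J$ has a special neighbor~$q_1$. If $v$ has a reduced word beginning with a node joined to~$q_1$, then $g$ has a reduced word ending in $jq_1$, for some $j\in J$ joined to~$q_1$.
\end{lemma}

\begin{proof}
A descent of $g$ in $J^\perp$ would be a second descent of $gv$. So the only descent of $g$ is the special neighbor~$q_1$. Let $q_1,\dots,q_l$ be its tail, and write $g=g'q_k\cdots q_1$ with lengths adding and $k$ maximal. If $g'=1$ then $gv$ begins with a single bond, which is impossible. So $g'$ has a descent~$j$, which is neither $q_k$ nor $q_{k+1}$. If $j=q_i$ with $i<k$, then $q_iq_k\cdots q_1=q_k\cdots q_1q_{i+1}$ gives $g$ another descent. The same happens if $j$ commutes with $q_1,\dots,q_k$. The remaining possibility is that $j\in J$ is joined to~$q_1$. Then it commutes with $q_2,\dots,q_k$.
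\end{proof}

Take an element of $\B$ and consider its last two letters. By lemma~\ref{lem-moves}, one of the following cases applies.

\begin{proof}[Case 1]
\emph{We have $gba\in\B$ for a triple bond, and $R$ has a quotient~$\F_2$.} The core $\{a,b\}$ of type~IV is tame. A free neighbor $q$ is not a descent of~$g$, because $qba=bqa$ ends with a single bond. By lemma~\ref{lem-tail}, $gba$ ends with $bq_1ba=q_1bq_1a$. The last two letters commute, which is a contradiction.
\end{proof}

\begin{proof}[Case 2]
\emph{We have $gst,gts\in\B$ for a tame core $\{s,t\}$ of type I or~II, and no descent of $g$ is a free neighbor.} By lemma~\ref{lem-tail} and symmetry we may suppose $g$ ends with $sq_1$. Then $gst$ ends with $sq_1st=q_1sq_1t$, hence with a single bond. This is a contradiction.
\end{proof}

\begin{proof}[Case 3]
\emph{As in case 2, except that some descent $r$ of $g$ is a free neighbor, say joined to~$s$.} For type~II we may assume that $R$ has no quotient $\F_2$, by case~1. Write $g=g_1r$. Since $gts=g_1trs$, lemma~\ref{lem-moves} shows that $r,s$ are joined by a double bond, that $R$ has a quotient $\F_2$, and that $g_1tsr\in\B$. So $J=\{r,s,t\}$ is a tame core of type~III, and
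\[
g_1rst,\quad g_1rts,\quad g_1tsr\ \in\ \B.
\]
We have $g_1\neq1$, since $rts$ begins with two commuting letters. Neither $r$ nor $t$ is a descent of~$g_1$. A descent $q\notin J$ would be a neighbor of $J$, hence joined to just one of $r,s,t$, by a single bond. Respectively, $qtsr=tsqr$, $qrts=rtqs$ or $qrst=rsqt$ would end with a single bond. So $g_1=g_2s$, and
\[
g_2srst,\quad g_2srts,\quad g_2stsr\ \in\ \B.
\]
We have $g_2\neq1$, by lemma~\ref{lem-moves}(1) applied to the inverse of $srst$. Since $rsrst=srsrt$ has two descents, $r$ is not a descent of~$g_2$. A free neighbor $q$ joined to $r$ is not one either, since $qstsr=stsqr$. The same holds with $t$ in place of~$r$. By lemma~\ref{lem-tail}, $g_2$ ends with $sq_1$. Then $g_2srts$ ends with $sq_1srts=q_1srtq_1s$, hence with a single bond. This last contradiction shows that no pair fails.
\end{proof}

\section{An obstruction}
\label{sec-obstruction}

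\noindent
Let $F$ be a field. Consider a family $\chi$ of homomorphisms $\chi_\beta:\U_\beta(F)\to F$, one for each root. Its \emph{support} $C$ is the set of $\beta$ with $\chi_\beta\neq0$. We call $\chi$ a \emph{character at} a chamber $x$ if every root of $C$ contains~$x$, and $\chi$ kills the Chevalley relators of every prenilpotent pair of roots containing~$x$. A \emph{trap} is a nonzero $\chi$ together with a root $H_0$, such that $H_0\subsetneq\beta$ for all $\beta\in C$ and $\chi$ is a character at every chamber of~$H_0$.

\begin{proposition}
\label{prop-obstruction}
Suppose a component of $A$ is large or is non-spherical of rank~$2$, and that it has a trap over a quotient field $F$ of~$R$. Let $\Lambda$ be $\St_A(R)$ or $\G_A(R)$. Then $\Lambda$ has no finite presentation, and no presentation on the $S_i$, $X_i(t)$ with relators of bounded length. If $A$ itself is large, then $\Lambda$ also has no presentation on these generators in which each relator involves only a proper subset of the nodes.
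\end{proposition}

\begin{proof}
Let $G$ be the Kac-Moody group of that component over~$F$, modulo its center. Then $\Lambda$ maps onto~$G$. From now on $W$, $\Phi$ and $\Sigma$ refer to that component.

\emph{Step 1: the twin building.} We recall some standard facts; see \cite[Chs.~6, 8, 12]{AB}, \cite{Remy} and \cite[\S3]{CM}. Let $T\subseteq N\subseteq G$ be the standard torus and the group generated by it and the~$S_i$. The group $G$ acts on the product $X$ of the Davis realizations of its two buildings. This is a CAT(0) cell complex. It contains the product $\Sigma\times\Sigma$ of the standard apartments, which we label so that $N/T=W$ acts diagonally. Every cell of $X$ is $G$-equivalent to one in $\Sigma\times\Sigma$, and points of $\Sigma\times\Sigma$ are $G$-equivalent only if they are $W$-equivalent. It follows that the cells containing $P\in\Sigma\times\Sigma$ lie in $G_P\cdot(\Sigma\times\Sigma)$.

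For $P=(x,y)$, let $\Psi(P)$ be the set of roots $\gamma$ with $x\in\gamma$ and $y\in-\gamma$, where the half-spaces are closed. If no wall contains both $x$ and $y$, then $\Psi(P)=\Psi(x',y')$ for some chambers $x',y'$, and $G_P=T\ltimes\U_{\Psi(P)}$. The distance from $x$ to $y$ extends to a $G$-invariant Lipschitz function $\eta$ on~$X$. It vanishes at the base point $o$ given by the two standard chambers.

\emph{Step 2: the group $Q$.} Choose a root $h\subset H_0$ strongly separated from $H_0$. This is possible by lemma~\ref{lem-strong}, or because no walls cross in the rank~$2$ case. We are free to replace $h$ by any root inside it. Fix $\beta\in C$. Replacing $h$ by $-s_h\beta$, we may suppose $\pair\beta h\geq2$. Put
\[
H'=-H_0,\qquad H=s_hH'\subset h,\qquad Z_0=H\times H'\subset\Sigma\times\Sigma,
\]
using closed half-spaces. No wall meets both $H$ and~$H'$. Let $Q$ be the subgroup generated by the groups $\U_{\Psi(P)}$ with $P\in Z_0$.

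We claim that $\pair\gamma h>0$ for all $\gamma\in\Psi(P)$ and $P\in Z_0$. If $\partial\gamma$ does not cross $\partial h$, then $\gamma$ and $h$ are equal or nested, and this is clear. If it does cross, then it misses $H$ and~$H'$. So $H$ lies in $\gamma$, in $-s_h\gamma$ and in~$h$, and the claim follows from $\gamma+(-s_h\gamma)=\pair\gamma h h$.

Grade the adjoint representation by $h^\vee$. By the claim, each element of $Q$ acts as the identity plus terms of higher degree. So an element of $Q\cap N$ fixes every real root space pointwise, which gives $Q\cap N=1$. By step~1, the stabilizer of $P\in Z_0$ in $Q$ is $\U_{\Psi(P)}$, and $Z_0$ is a strict fundamental domain for the action of $Q$ on $Z=QZ_0$. Put
\[
E=Q\cdot(H\times\partial H'),\qquad E'=Q\cdot(\partial H\times H').
\]
By step~1 again, $Z-(E\cup E')$ is open in~$X$. Let $X^0$ be its complement, a subcomplex.

\emph{Step 3: a cohomology class.} We use $Q$-equivariant cohomology with coefficients in~$F$. Since $Z_0$ is contractible, $H^1_Q(Z)$ is the group of compatible families of homomorphisms $\U_{\Psi(P)}\to F$, for $P\in Z_0$. The same description holds for $E$ and~$E'$. For $P\in Z_0$, the roots of $\Psi(P)$ share a chamber of $H\subset H_0$. So $\chi$ defines a class in $H^1_Q(Z)$. It vanishes on $E$, because $-\beta'$ is disjoint from $\partial H'$ for every $\beta'\in C$.

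Conjugation by a lift of $s_h$, composed with the Chevalley involution, is an automorphism $\theta$ sending $\U_\gamma$ to $\U_{-s_h\gamma}$. It sends $\U_{\Psi(x,y)}$ to $\U_{\Psi(s_hy,s_hx)}$. So $\chi'=\chi\circ\theta$ is a class in $H^1_Q(Z)$ vanishing on~$E'$. Lift $\chi$ and $\chi'$ to relative classes. By excision, their cup product lies in
\[
H^2_Q(Z,E\cup E')=H^2_Q(X,X^0).
\]
Let $\xi$ be its image in $H^2_Q(X)=H^2(Q)$. Then $\xi$ restricts to zero on $X^0$, and to $\chi\cup\chi'$ on each $\U_{\Psi(P)}$.

Put $\alpha=-s_h\beta\subset H$, so that $\alpha$ and $\beta$ lie in some $\Psi(P)$. We have $\chi_\alpha=\chi'_\beta=0$, while $\chi_\beta$ and $\chi'_\alpha$ are nonzero. Also $\alpha+\beta=\pair\beta h h$ is not a root, so $\U_\alpha(R)$ and $\U_\beta(R)$ commute in~$\Lambda$. Let $\Lambda'$ be the preimage of $Q$ in~$\Lambda$. Suitable elements of these two root groups define a homomorphism $\Z^2\to\Lambda'$ under which $\xi$ pulls back to a nonzero class. So $\xi$ has nonzero pullback in $H^2(\Lambda')$.

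\emph{Step 4: presentations.} Suppose $\Lambda$ has a presentation of one of the forbidden kinds, with Cayley $2$-complex~$Y$. Map $Y$ equivariantly to $X$ by sending the identity to~$o$, edges to geodesics, and $2$-cells to geodesic cones. We claim that $h$ can be chosen so that the image misses~$Z$.

For the first two kinds of presentation, the generators move $o$ a bounded distance and the relators have bounded length. So $\eta$ is bounded on the image. On $Z$ it is at least the distance between $H$ and $H'$, which we can make as large as we like. For the third kind, each $2$-cell maps into a translate of the product of the two standard residues of some proper type~$B$. If this met $Z$, then a $W$-translate of the Davis complex of $W_B$ would meet $H$ and~$H'$. All walls separating $H$ from $H'$ would then belong to one conjugate of~$\Phi_B$. But by lemma~\ref{lem-strong} we may choose $h$ inside a nested sequence of roots that lie in $H_0$ and span~$V$. This proves the claim.

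So $Y$ maps into $X^0$, and $\xi$ pulls back to zero on $Y/\Lambda'$. As $Y$ is simply connected, $H^2(\Lambda')\to H^2(Y/\Lambda')$ is injective. This contradicts step~3.
\end{proof}

\section{Construction of traps}
\label{sec-traps}

\noindent
In this section $A$ is connected. We will prove:

\begin{proposition}
\label{prop-traps}
If $A$ is not $2$-spherical, then it has a trap over every field, and it is large or has rank~$2$. If $A$ is $2$-spherical and has a core that is not tame, then it is large and has a trap over $\F_p$, for the prime $p$ of that core.
\end{proposition}

\begin{proof}[Proof for non-$2$-spherical $A$]
Choose $J=\{s,t\}$ with $W_J$ infinite, labeled so that $e=-\pair{\alpha_s}{\alpha_t}\geq2$. If $J$ has a neighbor $q$, then $(\alpha_q,\rho)$ is unbounded for $\rho\in\Phi_J$, so $A$ is large. Let $\chi$ be supported on $\alpha_t$ alone. It is a character at a chamber $x\in\alpha_t$ unless $\U_{\alpha_t}$ occurs on the right side of a Chevalley relation between roots containing~$x$. If it does, then there is a positive root $\gamma\not\ni x$ such that either
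\begin{itemize}
\item $\gamma$ and $\alpha_t$ are the simple roots of a plane; or
\item $\pair\gamma{\alpha_t}=-1$ (by lemma~\ref{lem-nested}).
\end{itemize}
Consider all positive roots $\gamma$ of these two kinds. Put $y_i=-\pair\gamma{\alpha_i}$, so $1\leq y_t\leq3$. The vector $e\alpha_s^\vee+2\alpha_t^\vee$ pairs nonpositively with every simple root. So $ey_s+2y_t\geq0$, and $y_s\geq-3$.

If $\gamma\in\Phi_J$ then $y_t=1$ and $y_s<0$. This forces $e=2$, which makes $y_t$ even, a contradiction. So $\gamma\notin\Phi_J$, and its $W_J$-orbit consists of positive roots. The lowest of these pairs nonpositively with $\alpha_s^\vee$ and $\alpha_t^\vee$, and negatively with one of them. Both coefficients of the positive coroots of $\Phi_J$ tend to infinity. Hence $\pair\gamma h\leq-4$ for all but finitely many $h\in\Phi_J^+$. The exceptional set can be taken independent of $\gamma$, since only finitely many pairs $(y_s,y_t)$ have $y_s<0$. Choose $h$ outside it with $-h\subsetneq\alpha_t$. Then $-h\subset\gamma$ for every~$\gamma$, so $\chi$ and $-h$ form a trap.
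\end{proof}

For the rest of the section, $A$ is $2$-spherical and $F=\F_p$ with $p=2$ or~$3$. Define a \emph{local character} at $x$ like a character, but using only classical pairs. By lemma~\ref{lem-rank2}(2), the condition is that in each plane, $\chi$ vanishes on the non-simple roots, apart from compatible values on the linked pair. A local character of $\Phi_J$ at the base chamber extends by zero to one of~$\Phi$. This is because a positive root of $\Phi_J$ can be non-simple only in planes contained in~$\Phi_J$.

\begin{lemma}
\label{lem-local}
A local character at $x$ is a character at~$x$.
\end{lemma}

\begin{proof}
By lemma~\ref{lem-nested}, we must show that $\chi_\beta=0$ if there is a root $\gamma$ with $x\in\gamma\subsetneq\beta$, $\pair\gamma\beta=1$ and $p\nmid\pair\beta\gamma$. Choose such a $\gamma$ with the shortest possible gallery from $\partial\beta$ to $\partial\gamma$. Among these galleries, choose one whose final segment in a rank~$2$ residue is as long as possible. Let $-\rho,-\sigma$ be the simple roots of this residue at the first chamber of the segment. Then $\gamma=i\rho+j\sigma$ with $i,j\geq1$. Both $\pair\rho\beta$ and $\pair\sigma\beta$ are nonnegative, for otherwise the segment could be lengthened. So we may suppose $i=\pair\rho\beta=1$ and $\sigma\perp\beta$.

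A shortest gallery crosses no wall orthogonal to~$\beta$, so the segment crosses $\partial\rho$ first. Thus $\rho$ and $s_\sigma\rho$ are closer to $\beta$ than $\gamma$ is. So $\gamma$ lies strictly between them in the $\sigma$-string. Therefore $\rho$ is long and $\gamma$ is short, and $\pair\beta\gamma=e\pair\beta\rho$ with $e=2$ or~$3$. One of $\rho$ and $s_\sigma\rho$ contains~$x$. By the choice of $\gamma$ its wall must cross $\partial\beta$, so $\pair\beta\rho\leq3$. Since $\pair\beta\gamma\geq4$ is prime to~$p$, we get $e=\pair\beta\rho=5-p$.

So $\beta,-\rho,-\sigma$ are simple roots of a reflection subgroup whose diagram is a chain of two double bonds if $p=3$, or of two triple bonds if $p=2$. In the positive system of this subgroup defined by $x$, the root $\beta$ is not simple, since $x\in\gamma\subsetneq\beta$. Looking at the end of a shortest gallery from $x$ to $\partial\beta$, we see that $\beta$ is non-simple in some plane of the subgroup. All labels are even, so this is a $B_2$ (if $p=3$) or $G_2$ (if $p=2$) in which $\beta$ is long. So $\chi_\beta=0$ by lemma~\ref{lem-rank2}(2).
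\end{proof}

Call a wall \emph{dangerous} if it is the wall of a root of the support~$C$, or crosses such a wall non-orthogonally. \emph{If $\chi$ is a local character at $x$, then it is one at any chamber not separated from $x$ by a dangerous wall.} Indeed, crossing a wall $\partial\gamma$ affects only the planes in which $\pm\gamma$ is simple. If $\partial\gamma$ is not dangerous, then a root of $C$ in such a plane is orthogonal to~$\gamma$, hence non-simple. Its linked partner would lie in $C$ and not be orthogonal to~$\gamma$. So these planes miss~$C$.

\begin{lemma}
\label{lem-deep}
Suppose $h_0\supset h_1\supset\cdots$ is a hyperbolic chain, $h_0\subsetneq\beta$ for all $\beta\in C$, and $\chi\neq0$ is a local character at a chamber $x\in h_{50}$. Then there is a trap.
\end{lemma}

\begin{proof}
By lemma~\ref{lem-chain}, the dangerous walls meeting $h_{50}$ are orthogonal to it. Choose $H_0\subset h_{50}$ strongly separated from $h_{50}$. It meets no wall orthogonal to $h_{50}$. After translating it by the group generated by the reflections in these walls, we may suppose it is on the same side of each of them as~$x$. Then no dangerous wall separates $x$ from a chamber of~$H_0$.
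\end{proof}

We will move along galleries, always using coordinates in which the current chamber is the base chamber. The \emph{value} of a node $i$ at a root $\beta$ is $n_i=-(\beta,\alpha_i)$. The \emph{step} $i$ replaces $\beta$ by $\beta+n_i\alpha_i$. It negates $n_i$ and adds $k_{ij}n_i$ to each other~$n_j$. (This is the numbers game of \cite[Ch.~4]{BB}.) A step is \emph{safe} if its value is at least~$2$ at every root of~$C$. A safe step crosses a non-dangerous wall, into a half-space strictly contained in every root of~$C$. An \emph{escape} is an infinite sequence of safe steps, all in one non-spherical $3$-node subdiagram~$K$. It crosses no wall twice.

\begin{lemma}
\label{lem-escape}
Suppose a nonzero local character has an escape. If $K=I$, suppose also that $W$ is not affine and $C$ is finite. Then $A$ is large and has a trap.
\end{lemma}

\begin{proof}
The group $W_K$ is a cocompact Euclidean or hyperbolic triangle group. For $i\in K$, the $i$-coefficient of a root of $\Phi_K$ measures the distance of its wall from a vertex of the triangle. So only finitely many roots of $\Phi_K^+$ have $i$-coefficient below any given bound.

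Suppose $K\neq I$. Then $K$ has a neighbor~$q$, and $(\alpha_q,\rho)$ is unbounded on $\Phi_K$, so $A$ is large. Put $K'=K\cup K^\perp$. We claim there is an $M$ such that any wall crossing $M$ walls of $\Phi_K$ belongs to $\Phi_{K'}$. Let $\gamma$ be a positive root outside $\Phi_{K'}$. We may suppose it is lowest in its $W_K$-orbit, so $(\gamma,\alpha_i)\leq0$ for $i\in K$. There is a positive combination $z$ of the $\alpha_i$, $i\in K$, with $(z,\alpha_i)\leq0$ for $i\in K$. The support of $\gamma$ contains a neighbor of~$K$, so $(\gamma,z)<0$. Hence $(\gamma,\alpha_i)\leq-1$ for some $i\in K$. So $\partial\gamma$ crosses only walls of $\Phi_K^+$ with $i$-coefficient less than~$2$, and the claim follows.

Let $x$ be the chamber reached after $M$ steps of the escape, and $h_1,\dots,h_M$ the half-spaces entered. Choose a root $H_0\subset-\alpha_q$ strongly separated from $-\alpha_q$. Every wall of $\Phi_{K'}$ meets $\alpha_q$, so none meets~$H_0$. Translating by $W_{K'}$, we may suppose $H_0$ is on the same side of each as~$x$. In particular $H_0\subset h_j$ for all~$j$. A dangerous wall separating $x$ from a chamber of $H_0$ would cross every $\partial h_j$, and so belong to $\Phi_{K'}$. That is impossible, so we have a trap.

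Now suppose $K=I$. Then $W$ acts cocompactly on the hyperbolic plane, so no two walls are asymptotic, and $A$ is large. Let $h$ be the first half-plane entered. A dangerous wall meeting $h$ crosses $\partial h$ and one of the finitely many walls of~$C$. So it meets a fixed compact set, and there are only finitely many such walls. They cut $h$ into convex polygons, one of which contains the rest of the escape. Being unbounded, this polygon has an open arc at infinity. So it contains a root, which we take for~$H_0$.
\end{proof}

Here are three tools for finding escapes.

\emph{Triangles.} Suppose $r,s,t$ are pairwise joined, and that at each root of $C$ we have
\begin{equation}
\label{eq-triangle}
n_t\geq2\quad\text{and}\quad n_s+n_t\geq\max(2,-n_r).
\end{equation}
Then $tsr\,tsr\cdots$ is an escape. Indeed its values $m_j$ satisfy $m_1,m_2\geq2$ and $m_3\geq m_1$, and inductively $m_j-m_{j-2}\geq m_{j-1}-m_{j-3}\geq0$.

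\emph{Chains.} Suppose $K$ is a chain with bonds $k,k'$, where $k^2+k'^2\geq4$. Repeat the three steps: middle node, first end, second end. Let the values in the $j$th round be $y_j,u_j,v_j$. For $j\geq2$,
\[
y_{j+1}=(k^2+k'^2-2)y_j-y_{j-1},\qquad u_{j+1}-u_{j-1}=k(y_{j+1}-y_j),
\]
and similarly for~$v_j$. So this is an escape if the first six values are at least~$2$ and $y_2\geq y_1$.

\emph{Repairs.} Suppose the step $i$ has value at least~$2$ at all roots of $C$ but one, $\beta$. Suppose its value there is $k=\sqrt2$ if $p=2$, or $k=\sqrt3$ if $p=3$. The only plane containing $\alpha_i$ and meeting $C$ is the one with simple roots $\alpha_i,\beta$. After the step, $\beta$ belongs to the linked pair of this plane. In the new coordinates its partner is $\beta^*=\alpha_i+k\beta$. Suppose $\beta^*$ can be obtained from a simple root by steps of which only one has value less than~$2$. Then $\beta^*$ is non-simple in no other plane, since each such plane accounts for a step of value less than~$2$. So adding $\beta^*$ to the support, with the appropriate value of~$\chi$, gives a local character at the new chamber. We call this \emph{repairing} the step.

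The last tool is special to triple bonds in characteristic~$2$.

\begin{lemma}
\label{lem-short}
Suppose $a\in J\subseteq I$, and that every bond at $a$ within $J$ is triple with $a$ short. Suppose some $\mu'\in W_{J-\{a\}}\alpha_a$ has $(\alpha_a,\mu')<-2$. Then $A$ has a trap over~$\F_2$.
\end{lemma}

\begin{proof}
Call the roots in $W_J\alpha_a$ short, and let $\Gamma$ be the Coxeter group generated by their reflections. No other node of $J$ is conjugate to~$a$. So any two crossing short walls lie in a $G_2$ plane, whose short roots form an $A_2$. Thus any two simple reflections of $\Gamma$ have product of order $3$ or~$\infty$. A \emph{decomposition} of a positive short root $\nu$ is an expression $\nu=\mu_1+\mu_2$ in such an $A_2$, with $\mu_1,\mu_2$ positive. Their difference is a multiple of a long root, so their heights differ. By lemma~\ref{lem-rank2}(2), a function $c$ from the positive short roots to $\F_2$ defines a local character if
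\begin{equation}
\label{eq-higher}
c(\nu)=c(\text{the higher summand})\quad\text{for every decomposition of every }\nu.
\end{equation}

Fix $\nu$, and form a graph whose vertices are the chambers of $\Gamma$ adjacent to $\partial\nu$ on its positive side. Each $A_2$ residue on $\partial\nu$ contains two of them, which we join by an edge. The graph is connected \cite[Prop.~2.7]{CM}. If $\nu$ is simple in the residue, then one end of the edge is above the other in the weak order of~$\Gamma$. Otherwise both ends are just above the lowest chamber of the residue, and we call the edge \emph{level}. The level edges correspond to the decompositions of~$\nu$.

Suppose two edges at a vertex $g$ do not go up. Then they correspond to two descents of~$g$, whose product must have order~$3$. So both edges lie in one residue of type~$\widetilde A_2$. There $\partial\nu$ is a Euclidean line, along which the level edges form an interval and the other edges go up away from it. So both edges are level. It follows that a path without backtracking keeps going up once it has gone up. We draw two conclusions.
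\begin{enumerate}
\item[(a)] Any two level edges are connected by level edges, consecutive ones lying in a common $\widetilde A_2$ residue.
\item[(b)] If there is a level edge, then every vertex is equal to or above an end of a level edge.
\end{enumerate}

We claim that $c$ can be prescribed arbitrarily on the indecomposable roots and extended to satisfy \eqref{eq-higher}. Use induction on height. By (a), it suffices to compare two decompositions of $\nu$ in an $\widetilde A_2$ subsystem. Let its simple roots be $\mu_1,\mu_2,\mu_3$, in order of increasing height. For a positive root $\rho$ of the subsystem, let $m(\rho)$ be the last $\mu_i$ occurring in~$\rho$. In any decomposition of $\rho$ within the subsystem, the higher summand also involves $m(\rho)$. (The only case to check is when one summand is $\mu_1+\mu_2$. The other is then not $\mu_3$, because $(\mu_1+\mu_2,\mu_3)=-2$, so it is higher.) By induction, both decompositions give $\nu$ the value $c(m(\nu))$. This proves the claim.

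The roots $\alpha_a$ and $\mu'$ are simple for~$\Gamma$, because $W_{J-\{a\}}$ preserves the positive short roots. So the positive roots of the infinite dihedral group they generate are indecomposable. Choose one, $\mu$, far enough out that there is a hyperbolic chain with $\mu\supsetneq h_0\supset\dots\supset h_{50}\ni1$ in this dihedral group. Let $c$ be $1$ on $\mu$ and $0$ on the other indecomposable roots.

We show by induction that if $c(\nu)=1$ then all vertices of the graph of $\nu$ lie outside~$h_0$. This is clear for~$\mu$. For decomposable $\nu$, each vertex lies above the lowest chamber of the residue of some level edge, by~(b). That chamber is a vertex of the graph of the higher summand, so it is outside~$h_0$. Hence so is everything above it. Thus $h_0\subsetneq\nu$ whenever $c(\nu)=1$, and lemma~\ref{lem-deep} applies.
\end{proof}

Now let $J$ be a core that is not tame. Then one of the following configurations occurs.
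\begin{enumerate}
\item[(A)] A neighbor $q$ that is neither free nor special.
\item[(B)] Two special neighbors $q_1,q$ that are not joined.
\item[(C)] A chain $q_1,\dots,q_l$ of single bonds, with $q_1$ special and no other $q_i$ joined to $J$, and a further neighbor $q$ of $J$ that is joined to $q_l$ and no other~$q_i$.
\item[(D)] Such a chain, and either a further node $q$ joined to $q_l$ by a multiple bond, or two further nodes $q,q'$ joined to~$q_l$. These are not joined to $J$ or to the other~$q_i$.
\end{enumerate}
To see this, suppose (A) and (B) do not occur. Then some special $q_1$ does not begin a tail. Follow the diagram from $q_1$ as long as there is a unique way forward, along a single bond to a node not joined to~$J$. The process stops at (C) or~(D).

In (B), (C) and (D) we define the \emph{excursion} to be the sequence of steps
\[
q_1q,\qquad q_1\cdots q_lq,\qquad q_1\cdots q_l\,q\,(q')\,q_l\cdots q_1
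\]
respectively. Suppose $\beta\in\Phi_J^+$ and that $q_1$ has value $m>0$ at~$\beta$. Then every step of the excursion has value at least~$m$. In (C), the value of the last step is at least $m$ plus the original value of~$q$. In (D), the steps on the way back all have the same value, which is at least $-m+2m$.

\begin{proof}[Case 1 of proposition~\ref{prop-traps}]
\emph{The core $\{s,t\}$ has type I or~II.} Put $k=k_{st}$. Start with a local character supported on the linked pair $\beta=\alpha_t+k\alpha_s$, $\beta'=\alpha_s+k\alpha_t$. At $\beta$ we have $(n_s,n_t)=(-k,k^2-2)$, and at $\beta'$ the reverse.

In configurations (B)--(D), the step $q_1$ has value $1+k$ at both roots, so the excursion is safe. After its first step, $n_s,n_t\geq1$. In (B) and (D), its last step is a special neighbor $r$, of some value $f\geq2$. Afterwards $n_r=-f$ and $n_s,n_t\geq1+f$, so \eqref{eq-triangle} holds. In (C), say $q$ is joined to $t$. After the excursion $n_t\geq2$, $n_s\geq1$ and $n_{q_1}\geq0$. So \eqref{eq-triangle} holds with $r=q_1$.

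In configuration (A), write $r$ for~$q$. First suppose it is joined to both nodes, say with $k_{rt}\geq\sqrt2$. The step $r$ has values $m=k_{rt}+kk_{rs}$ at $\beta$ and $m'=k_{rs}+kk_{rt}$ at $\beta'$, so it is safe. Afterwards, at $\beta$ we have $n_t\geq m$ and $n_s=-k+k_{rs}m>0$. At $\beta'$ we have $n_s\geq m'$ and $n_t=k_{rs}k_{rt}+k(k_{rt}^2-1)\geq2\sqrt2$. So \eqref{eq-triangle} holds.

Otherwise $r$ is joined to just one node, say $s$, by a triple bond. In type~I, the triple bond is a core of type~IV that is not tame, which case~3 treats. In type~II, the step $r$ has values $3$ and $\sqrt3$. We repair it by $\beta'^*=ts\alpha_r$, which is obtained from $\alpha_r$ by steps of values $\sqrt3,3$. The support is now as follows, with coefficients in the order $r,s,t$.
\[
\begin{array}{c|c}
\text{root}&\text{values of the steps }s,r,t,s,r,t\\
\hline
(3,\sqrt3,1)&2\sqrt3,\ 3,\ 7,\ 8\sqrt3,\ 21,\ 17\\
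(\sqrt3,1,\sqrt3)&4,\ 3\sqrt3,\ 3\sqrt3,\ 14,\ 11\sqrt3,\ 11\sqrt3\\
(1,\sqrt3,3)&2\sqrt3,\ 7,\ 3,\ 8\sqrt3,\ 17,\ 21
\end{array}
\]
So the chain criterion gives an escape. In every configuration, lemma~\ref{lem-escape} finishes the proof.
\end{proof}

\begin{proof}[Case 2 of proposition~\ref{prop-traps}]
\emph{The core $J=\{r,s,t\}$ has type~III.} It is affine, with null vector $\delta=\alpha_r+\sqrt2\alpha_s+\alpha_t$. The coefficients of a root of $\Phi_J$ have the form
\[
(c_r,c_s,c_t)=(z+\e_r,\ \sqrt2z,\ z+\e_t),\qquad\e_r^2+\e_t^2=1,
\]
and then $(n_r,n_s,n_t)=(-2\e_r,\sqrt2(\e_r+\e_t),-2\e_t)$. The coefficient $c_s$ is an odd integer for conjugates of $\alpha_s$, and lies in $\sqrt2\Z$ for the other roots.

Let $C$ be the set of roots of $\Phi_J$ with $c_s>2$. The simple roots of a plane in $\Phi_J$ have $s$-coefficients $i$ and $j\sqrt2$, with $i$ odd. Its linked roots have $s$-coefficients $i+2j$ and $(i+j)\sqrt2$. Each lies in $C$ just if $(i,j)\neq(1,0)$. So $C$ is the support of a local character over~$\F_2$. Its roots have $z\geq2$, so $c_s\geq2\sqrt2$ and $c_r,c_t\geq1$.

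Taking steps outside $J$ increases $n_r,n_s,n_t$ by some amounts $e_r,e_s,e_t\geq0$, which depend on the root. We claim that there is then an escape in $J$ if either
\[
\text{(i)}\ \ e_s\geq2c_s\text{ on all of }C,\qquad\text{or}\qquad\text{(ii)}\ \ e_r\geq c_r+1\text{ on all of }C.
\]
For (i), take any infinite reduced gallery in $W_J$ that crosses no wall of $\Phi_{\{r,t\}}$. Roots of $\Phi_J$ have inner products at most~$2$, so every step has value at least $e_s-2>2$. For (ii), repeat $rsts$, which is a translation. The roots crossed are
\begin{equation}
\label{eq-three-walls}
\alpha_r,\qquad\alpha_s+\sqrt2\alpha_r,\qquad\alpha_s+\sqrt2\alpha_r+\sqrt2\alpha_t,
\end{equation}
plus nonnegative multiples of~$\delta$. The value of $\delta$ is nonnegative. The values of these three roots are at least $e_r-2\e_r\geq z+1-\e_r\geq2$ and $\sqrt2(e_r-\e_r\pm\e_t)\geq\sqrt2z>2$. This proves the claim. Of course $r$ may be replaced by $t$ in (ii).

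A special neighbor has value $c_s>2$, so excursions are safe. After the excursion, (i) holds in configurations (B) and (D). In (C), (i) holds if $q$ is joined to~$s$, and (ii) or its mirror image holds otherwise.

In configuration (A), if $q$ is joined to two or three nodes, we may suppose $r$ is one of them. Then the step $q$ has value at least $c_r+1$, so it is safe and (ii) holds after it. If $q$ is joined only to $s$, by a multiple bond, then the step is safe and (i) holds. If $q$ is joined only to $r$ or $t$ by a triple bond, then case~3 applies to that bond.

There remains the case that $q$ is joined only to $r$, say, by a double bond. The step $q$ has value $\sqrt2c_r$. This is at least~$2$, except at the root $\beta=(1,2\sqrt2,2)$. We repair it by $\beta^*=\alpha_q+\sqrt2\beta=stsr\alpha_q$, which is obtained from $\alpha_q$ by steps of values $\sqrt2,2,2\sqrt2,2$. On the old roots $e_r=2c_r$, so (ii) holds. At $\beta^*$ we have $(n_r,n_s,n_t)=(3\sqrt2,-2,0)$. So the roots \eqref{eq-three-walls} have values $3\sqrt2,4,4$ there, and $\delta$ has value~$\sqrt2$. Thus repeating $rsts$ is again an escape.
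\end{proof}

\begin{proof}[Case 3 of proposition~\ref{prop-traps}]
\emph{The core $\{a,b\}$ has type~IV.} We begin with the configurations covered by lemma~\ref{lem-short}. Suppose that the nodes of the configuration outside the core are not joined to~$a$. Starting from $\alpha_a$, take the step $b$, then the excursion (or just the step $q$ in configuration~(A)), and then $b$ again. Both steps $b$ have value at least~$\sqrt3$. So the resulting root $\mu'$ has $(\alpha_a,\mu')\leq2-6$, and the lemma applies.

Next suppose, in configuration (A), that $q$ is joined only to $a$, by a triple bond. If $a$ is its long node, then the previous paragraph applies to the core $\{q,a\}$. If $a$ is its short node, then the lemma applies with $\mu'=qb\alpha_a$.

For the other instances of (A), write $r$ for $q$, and start with the local character supported on $\beta_1=\alpha_a+\sqrt3\alpha_b$ and $\beta_2=2\alpha_a+\sqrt3\alpha_b$. The values $(n_a,n_b)$ at these roots are $(1,-\sqrt3)$ and $(-1,0)$. If $r$ is joined to both nodes, then the step $r$ has values $m_1\geq1+\sqrt3$ and $m_2\geq2+\sqrt3$. Afterwards $n_a>m_1$ and $n_b\geq1$ at $\beta_1$, while $n_a\geq m_2-1$ and $n_b\geq m_2$ at~$\beta_2$. So \eqref{eq-triangle} holds with $(t,s)=(a,b)$.

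Now suppose $r$ is joined only to $a$, by a double bond. The step $r$ has values $\sqrt2$ and $2\sqrt2$. We repair it by $\beta_3=ba\alpha_r$, obtained from $\alpha_r$ by steps of values $\sqrt2,\sqrt6$. We next take the steps $a$, $b$, $r$. Their values at the three roots are
\[
(3,\ 3,\ 2\sqrt2),\qquad(2\sqrt3,\ 3\sqrt3,\ \sqrt6),\qquad(2\sqrt2,\ \sqrt2,\ 4).
\]
We repair the last step by $\beta_4=baraba\,\alpha_r$, obtained from $\alpha_r$ by steps of values $\sqrt2,\sqrt6,2\sqrt2,4,2\sqrt2,3\sqrt6$. The support is now as follows, with coefficients in the order $a,b,r$.
\[
\begin{array}{c|c}
\text{root}&\text{values of the steps }a,b,r,a,b,r\\
\hline
(4,3\sqrt3,3\sqrt2)&7,\ 5\sqrt3,\ 5\sqrt2,\ 18,\ 13\sqrt3,\ 13\sqrt2\\
(5,4\sqrt3,3\sqrt2)&8,\ 5\sqrt3,\ 7\sqrt2,\ 21,\ 16\sqrt3,\ 14\sqrt2\\
(3\sqrt2,2\sqrt6,5)&5\sqrt2,\ 4\sqrt6,\ 6,\ 13\sqrt2,\ 9\sqrt6,\ 20\\
(5\sqrt2,4\sqrt6,5)&7\sqrt2,\ 4\sqrt6,\ 14,\ 19\sqrt2,\ 15\sqrt6,\ 24
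\end{array}
\]
So the chain criterion gives an escape. This finishes configuration (A).

The only configuration left is (C), with $q$ a free neighbor. Let $L=\{a,b,q_1,\dots,q_l\}$, and let $C$ be the set of positive roots in $W_L\alpha_a$ whose support contains~$q_l$. Linked roots have the form $\mu$ and $\mu+\sigma$, where $\sigma$ and $\mu-\sigma$ have nonnegative coefficients. So one involves $q_l$ just if the other does, and $C$ is the support of a local character. It is invariant under $W_{\{a,b\}}$, and each of its roots involves $a$, $b$ and~$q_l$.

The diagram $K=\{q,a,b\}$ is affine. Take an infinite reduced gallery in $W_K$ that crosses no wall of $\Phi_{\{a,b\}}$. Each root it crosses is $W_{\{a,b\}}$-equivalent to a root $\gamma\in\Phi_K^+$ that involves $q$ and has $(\gamma,\alpha_a),(\gamma,\alpha_b)\leq0$. One of these two numbers is at most~$-1$, since $\gamma$ is not a null vector. Also $(\gamma,\alpha_{q_i})\leq0$ for all~$i$, and $(\gamma,\alpha_{q_l})\leq-1$. So $(\gamma,\beta)\leq-2$ for all $\beta\in C$, and the gallery is an escape.
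\end{proof}

\section{Finite presentations}
\label{sec-fp}

\noindent
We can now prove the results stated in the introduction.

\begin{proof}[Proof of theorem~\ref{thm-main}]
Section~\ref{sec-iso} shows that (1) implies (2). The implications (2)$\Rightarrow$(3)$\Rightarrow$(4) follow from the presentations recalled in section~\ref{sec-background}. If (1) fails, then proposition~\ref{prop-traps} gives a trap for some component of $A$, over a quotient field of~$R$. By proposition~\ref{prop-obstruction}, (4) fails and neither group is finitely presented.
\end{proof}

\begin{proof}[Proof of corollary~\ref{cor-CT}]
The group $\PSt_A(R)$ is the direct limit of the groups $\PSt_B(R)$ with $B$ of rank${}\leq2$ \cite[Cor.~1.3]{Amalgams}. If $A$ is admissible, then theorem~\ref{thm-main} lets us replace $\PSt$ by $\St$ throughout. The extra relations defining $\G$ involve one node each, so the result holds for $\G$ too. If $A$ is not admissible, then it is large, and the last statement of proposition~\ref{prop-obstruction} applies.
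\end{proof}

\begin{proof}[Proof of corollary~\ref{cor-fp}]
For such rings, $\PSt_A(R)$ is finitely presented for every $A$ \cite[Thm.~1.4(i)]{Amalgams}. Their unit groups are finitely generated, so $\G_A(R)$ is finitely presented whenever $\St_A(R)$ is \cite[Thm.~1.5]{Amalgams}. Now apply theorem~\ref{thm-main}. For $R=\F_q$ with $q\geq4$, admissibility means just that $A$ is $2$-spherical.
\end{proof}

\begin{remark}[Other root data]
We have used the simply-connected form of $\G_A$. Over a finite field it maps to the group of any other root datum with the same matrix, with finite kernel and cokernel. So over finite fields, corollary~\ref{cor-fp} holds for all root data.
\end{remark}

\begin{remark}[Larger rings]
Suppose $A$ has no $A_1$ components and $R$ is a finite module over a subring generated by finitely many units. Using \cite[Thm.~1.4(ii)]{Amalgams}, the same argument shows that $\St_A(R)$ is finitely presented just if $A$ is $R$-admissible. For a general finitely generated ring, theorem~\ref{thm-main} reduces the finite presentability of $\St_A(R)$ to that of $\PSt_A(R)$ for admissible~$A$. We have not settled that question.
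\end{remark}

\begin{thebibliography}{99}

\bibitem{AB} P. Abramenko and K. S. Brown, \emph{Buildings: Theory and Applications}, Graduate Texts in Math. 248, Springer, 2008.

\bibitem{AG} P. Abramenko and Z. Gates, Finite presentability of Kac-Moody groups over finite fields, arXiv:1912.05611.

\bibitem{AM} P. Abramenko and B. M\"uhlherr, Pr\'esentations de certaines $BN$-paires jumel\'ees comme sommes amalgam\'ees, \emph{C. R. Acad. Sci. Paris S\'er. I} 325 (1997), 701--706.

\bibitem{Affine} D. Allcock, Presentation of affine Kac-Moody groups over rings, arXiv:1409.0176.

\bibitem{Amalgams} D. Allcock, Steinberg groups as amalgams, arXiv:1307.2689.

\bibitem{AC} D. Allcock and L. Carbone, Presentation of hyperbolic Kac-Moody groups over rings, \emph{J. Algebra} 445 (2016), 232--243.

\bibitem{Bischof} S. Bischof, Uncountably many $2$-spherical groups of Kac-Moody type of rank $3$ over $\F_2$, arXiv:2504.17513.

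\bibitem{BB} A. Bj\"orner and F. Brenti, \emph{Combinatorics of Coxeter Groups}, Graduate Texts in Math. 231, Springer, 2005.

\bibitem{Brown} K. S. Brown, Finiteness properties of groups, \emph{J. Pure Appl. Algebra} 44 (1987), 45--75.

\bibitem{Caprace} P.-E. Caprace, Conjugacy of $2$-spherical subgroups of Coxeter groups and parallel walls, arXiv:math/0508057.

\bibitem{CM} P.-E. Caprace and B. M\"uhlherr, Isomorphisms of Kac-Moody groups which preserve bounded subgroups, \emph{Adv. Math.} 206 (2006), 250--278.

\bibitem{CS} P.-E. Caprace and M. Sageev, Rank rigidity for CAT(0) cube complexes, \emph{Geom. Funct. Anal.} 21 (2011), 851--891.

\bibitem{Dyer} M. Dyer, Reflection subgroups of Coxeter systems, \emph{J. Algebra} 135 (1990), 57--73.

\bibitem{Morita} J. Morita, Commutator relations in Kac-Moody groups, \emph{Proc. Japan Acad. Ser. A} 63 (1987), 21--22.

\bibitem{MR} J. Morita and U. Rehmann, A Matsumoto-type theorem for Kac-Moody groups, \emph{T\^ohoku Math. J.} 42 (1990), 537--560.

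\bibitem{Remy} B. R\'emy, Groupes de Kac-Moody d\'eploy\'es et presque d\'eploy\'es, \emph{Ast\'erisque} 277 (2002).

\bibitem{Tits} J. Tits, Uniqueness and presentation of Kac-Moody groups over fields, \emph{J. Algebra} 105 (1987), 542--573.

\end{thebibliography}

\end{document}
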